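\documentclass{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pois}{\mathrm{Pois}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Gc}{\Gamma^{\mathrm{cap}}}
\newcommand{\Gt}{\Gamma^{\mathrm{tr}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\phi}{\varphi}

\begin{document}
\allowdisplaybreaks

\title{The reconstruction threshold for colourings with many colours}
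\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the reconstruction threshold of the $k$-colouring model on regular and Poisson trees is
$k\big(\log k+\log\log k+\beta_*-\Theta(\frac{\log\log\log k}{(\log\log k)^2})\big)$.
The constant $\beta_*<0.88$ is given by the unique solution of a distributional equation.
\end{abstract}

\section{Introduction}

Give the root of a tree one of $k$ colours, and let every other vertex choose uniformly among the colours that differ from its parent's. The reconstruction problem asks whether the colours at level $n$ retain information about the root as $n\to\infty$. The degree at which they begin to do so is conjectured to be the one at which the colourings of a sparse random graph break into clusters \cite{KMRSZ,MM}.

For large $k$ this degree has been known to two orders. Sly \cite{Sly} (see also \cite{BVVW,Ef}) proved non-reconstruction when
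\[
d\le k(\log k+\log\log k+1-\log 2-o_k(1)).
\]
In the other direction, the leaves determine the root outright with non-vanishing probability once
\begin{equation}\label{eq:freezing}
d\ge k(\log k+\log\log k+1+o_k(1)),
\end{equation}
and the root is then called \emph{frozen} \cite{MP,Sem,Mol}. Sly and Zhang \cite{SZ} showed that reconstruction persists when the $1$ in \eqref{eq:freezing} is lowered to some unspecified constant smaller than $1$. To our knowledge these remain the best rigorous bounds. Budzynski and Semerjian \cite{BS} predicted, by a non-rigorous calculation, that the third term is a constant characterised by a functional equation, and they estimated it numerically as $0.871$.

We prove that the third term is indeed a constant and identify it. We also find the order of the fourth term, which is negative and decays very slowly.

\subsection{Definitions and Main Results}

For a distribution $\xi$ on the non-negative integers, let $\mathcal T_\xi$ be the law of the Galton--Watson tree with offspring distribution $\xi$. We write $\mathcal T_d$ for the $d$-ary tree and $\mathcal T_{\pois(d)}$ for the Poisson tree. Given a tree $T$ with root $\rho$, let $T_n$ be its first $n$ levels and $L_n$ its set of vertices at level $n$. In the \emph{$k$-colouring model}, $\sigma_\rho$ is uniform on $[k]$, and each child of a vertex $v$ independently receives a uniform colour from $[k]\setminus\{\sigma_v\}$.

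\begin{defn*}[Reconstruction]
The model is \emph{reconstructible} for $\mathcal T_\xi$ if
\[
\limsup_{n\to\infty}\E_{T\sim\mathcal T_\xi}d_{\mathrm{TV}}\big(P(\sigma_{L_n}\in\cdot\mid T,\sigma_\rho=1),\,P(\sigma_{L_n}\in\cdot\mid T,\sigma_\rho=2)\big)>0,
\]
and \emph{non-reconstructible} otherwise.
\end{defn*}

The constant in our result comes from an equation that does not involve $k$.

\begin{prop}\label{prop:const}
There is exactly one law of a symmetric real random variable $X$ such that
\begin{equation}\label{eq:rde}
\E e^{itX}=\exp\Big(-2\E\Big[\sqrt{1+e^{-X}}\,\big(1-\cos(t\log(1+e^X))\big)\Big]\Big),\qquad t\in\R.
\end{equation}
The constant
\[
\beta_*:=\E\frac{2}{1+\sqrt{1+\sech(X/2)}}
\]
satisfies $0.828<2\sqrt2-2\le\beta_*<0.88$.
\end{prop}

\begin{thm}\label{thm:main}
Let $\eps_k=\log\log\log k/(\log\log k)^2$. There are absolute constants $c,C,k_0>0$ such that for $k\ge k_0$, and for both $\mathcal T_d$ and $\mathcal T_{\pois(d)}$, the $k$-colouring model is
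\begin{enumerate}
\item reconstructible if $d\ge k(\log k+\log\log k+\beta_*-c\,\eps_k)$;
\item non-reconstructible if $d\le k(\log k+\log\log k+\beta_*-C\eps_k)$.
\end{enumerate}
\end{thm}

In particular, reconstruction without freezing occurs on an interval of degrees of length $(1-\beta_*+o_k(1))k$, which exceeds $0.12k$. The proof also gives a bound with no error term: for every $k\ge3$, the model is reconstructible for $\mathcal T_{\pois(d)}$ if $d>1$ and $\frac{d-1}{k-1}-\log d\ge\beta_*$. We do not determine the coefficient of $\eps_k$, and we certify the numerical value of $\beta_*$ only to the accuracy stated in Proposition~\ref{prop:const}.

\subsection{Background from Statistical Physics}

The cavity method predicts that, as the degree of a random graph grows, its colourings first split into clusters and only later acquire frozen vertices \cite{KMRSZ,ZK}. Both events occur near $d=k\log k$, where shattering has been proved \cite{AC}. Galanis and Zhang \cite{GZ} have recently given an efficient sampler up to this leading order. The two transitions differ in the third term of the expansion, which is why that term is of interest.

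The prediction of \cite{BS} is obtained by letting $k\to\infty$ at fixed depth. This leaves a recursion on measures in which $k$ no longer appears, and the recursion $\Gamma_\beta$ below is our form of that limit. The analysis in \cite{BS} also gives the lower bound $1+\log(2\sqrt2-2)\approx0.812$ for the constant. Starting from the same prediction, Wang, Yin, Yu and Zhang \cite{WYYZ} located the reconstruction threshold of random $k$-SAT at $\frac{2^k}{k}(\log k+\log\log k+\gamma_*+o_k(1))$, where $\gamma_*$ is the critical value of such a limiting recursion. Their error term is $(\log\log k)^{-1/16}$ from below and an unquantified $o_k(1)$ from above. Theirs is the closest rigorous result to ours. It concerns binary variables, and we do not use it.

The fourth term cannot be seen in the limiting recursion. At finite $k$, log-likelihood ratios are effectively cut off at a size of order $\log\log k$, and this shifts the critical point. The effect is analogous to the shift of a travelling front by a cutoff, found by Brunet and Derrida \cite{BD}. The extra factor $\log\log\log k$ comes from the recurrence of a random walk with Cauchy tails. These tails also explain the trial density $e^{y/2}y^{-2}$ used in \cite{SZ}: after tilting by $e^{-y/2}$, it has the same decay as the solution of \eqref{eq:rde}.

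\subsection{Outline of the proof}

We follow the law of the log-likelihood ratio between two colours, and we compare such laws through their convolutions with $e^{-|y|/2}$. In this order the limiting recursion is monotone. In Section~\ref{sec:compare} we place the true recursion between two monotone modifications of it, each with a cutoff at scale $\log\log k$. One comparison is a union bound over competing colours. The other reveals extra information so that at most two colours remain possible at each vertex. In Section~\ref{sec:tech} we show that a cutoff at scale $K$ moves the critical point by an amount of order $\log K/K^2$. Two calculations are deferred to Section~\ref{sec:app}.

\section{Comparison with a limiting recursion}\label{sec:compare}

We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$, and $x\asymp y$ if also $y\lesssim x$. Unnumbered constants $c,C>0$ are absolute and may change from line to line. A \emph{measure} is a finite positive measure on $\R$. An \emph{exponent} is a functional on bounded Lipschitz functions of the form
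\[
\mu(f)=af(0)+\int(f(x)-f(0))\,\nu(dx),\qquad a\in\R,\quad \nu\ge0,\quad\int\min(1,|x|)\,\nu(dx)<\infty.
\]
Every measure is an exponent. We write $|\mu|=\mu(1)=a$ for the mass, $\hat\mu(t)=\mu(e^{it\cdot})$ for the Fourier transform and $\check\mu$ for the reflection. Let $\exp(\mu)$ be $e^a$ times the law of the sum of the points of a Poisson process with intensity $\nu$. This measure has Fourier transform $e^{\hat\mu}$, and it equals $\sum_j\mu^{*j}/j!$ when $\nu$ is finite.

\begin{defn}[Domination]
The \emph{potential} of $\mu$ is $U_\mu(y):=\mu(e^{-|\cdot-y|/2})$. We write $\mu\preceq\mu'$ if $U_\mu\le U_{\mu'}$ everywhere.
\end{defn}

The potential is continuous and integrable. For $f\in C^2$ with $f,f',f''$ bounded,
\begin{equation}\label{eq:pot}
\widehat{U_\mu}(t)=\frac{\hat\mu(t)}{\frac14+t^2},\qquad \int U_\mu=4|\mu|,\qquad \mu(f)=\int\big(\tfrac14f-f''\big)U_\mu .
\end{equation}

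\begin{prop}\label{prop:order}
Let $\mu\preceq\mu'$ be exponents.
\begin{enumerate}
\item $|\hat\mu'(t)-\hat\mu(t)|\le(1+4t^2)(|\mu'|-|\mu|)$. In particular $|\mu|\le|\mu'|$, with equality only if $\mu=\mu'$.
\item $U_{\exp\mu'}-U_{\exp\mu}=\int_0^1\exp\big((1-s)\mu+s\mu'\big)*(U_{\mu'}-U_\mu)\,ds$. Hence $\exp\mu\preceq\exp\mu'$.
\item Convolution with a measure preserves the order between measures.
\item A $\preceq$-increasing sequence of measures with bounded masses converges weakly, and its potentials converge pointwise and in $L^1$.
\end{enumerate}
\end{prop}
\begin{proof}
Part 1 follows from \eqref{eq:pot}, part 2 is checked by taking Fourier transforms, and part 3 holds because $U_{m*m'}=m*U_{m'}$. In part 4 the potentials converge in $L^1$ by monotone convergence. Tightness follows from $m([r,\infty))\le\frac12\int_r^\infty U_m$ and its mirror image, and a measure is determined by its potential.
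\end{proof}

For $a,b\ge0$ let $[a,b]:=\sqrt{ab}\,\delta_{\log(a/b)}$, which is $0$ if $ab=0$. Then
\begin{equation}\label{eq:bracket}
U_{[a,b]}(y)=\min(ae^{-y/2},be^{y/2}),\qquad [a,b]*[a',b']=[aa',bb'].
\end{equation}
If two probability laws have densities $a$ and $b$, we call $\int[a,b]$ their \emph{pair measure}. It is dominated by $\delta_0$, and its mass is at least $1-d_{\mathrm{TV}}$. On pair measures, $\preceq$ is Blackwell's comparison of experiments \cite{Bl}, with the smaller measure the more informative. We shall apply it to measures that do not come from any experiment.

\subsection{The limiting recursion and its cutoffs}

Put $p=p(x)=1/(1+e^x)$ and $q=1-p$. For an even measure $m$, define the exponents
\[
A^+m:=\int\Big(\sqrt{1+e^{-x}}\,\delta_{\log(1+e^x)}-e^{-x/2}\delta_0\Big)m(dx),\qquad Am:=A^+m+(A^+m)^\vee .
\]
Since $m$ is even,
\begin{equation}\label{eq:Ahat}
\widehat{Am}(t)=\int\Big(\frac{\cos(t\log p)}{\sqrt q}+\frac{\cos(t\log q)}{\sqrt p}-\frac1{\sqrt{pq}}\Big)m(dx).
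\end{equation}
For even functions define
\[
\sA u(y):=\sqrt{1-e^{-|y|}}\;u\big(\log(e^{|y|}-1)\big),\qquad
\sA^\dagger f(x):=q^{3/2}f(\log p)+p^{3/2}f(\log q).
\]
The substitution $y=\log(1+e^x)$ gives
\begin{equation}\label{eq:adj}
\int f\,\sA u=\int(\sA^\dagger f)\,u,\qquad\text{where}\quad 1-\sA^\dagger1=p(1-\sqrt p)+q(1-\sqrt q)\gtrsim e^{-|x|}.
\end{equation}

\begin{lem}\label{lem:A}
For an even measure $m$ we have $U_{A^+m}=\ind_{y>0}\,\sA U_m$ and $U_{Am}=\sA U_m$. Moreover
\begin{equation}\label{eq:V}
0\le U_m(y)-U_{Am}(y)\le U_m(0)\,e^{-|y|/2}.
\end{equation}
\end{lem}
\begin{proof}
With $(a,b)=(e^{x/2},e^{-x/2})$ we have $\delta_x=[a,b]$, and the integrand defining $A^+m$ is $[a+b,b]-[b,b]$. By \eqref{eq:bracket}, the potential of this integrand vanishes for $y\le0$. For $y>0$ we get
\begin{equation}\label{eq:min}
e^{y/2}U_{A^+m}(y)=\int\min(a,b(e^y-1))\,dm,\qquad e^{y/2}U_m(y)=\int\min(a,be^y)\,dm .
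\end{equation}
The first integral is $e^{y/2}\sA U_m(y)$. The difference of the two integrands lies between $0$ and $\min(a,b)$, which gives \eqref{eq:V}.
\end{proof}

Thus $A^+$ and $A$ preserve $\preceq$. Define $H_m(t):=\hat m(t)-\widehat{Am}(t)$. By \eqref{eq:adj}, $H_m(0)$ is increasing in $m$. By \eqref{eq:V} and Proposition~\ref{prop:order}(1),
\begin{equation}\label{eq:H}
|H_m(t)|\le(1+4t^2)H_m(0).
\end{equation}

For $K>0$, let $C_K$ move any mass at $x>K$ to the point $K$, multiplying it by $e^{-(x-K)/2}$. Then
\begin{equation}\label{eq:CK}
U_{C_K\mu}(y)=U_\mu(y)\ \text{ for }y\le K,\qquad U_{C_K\mu}(y)=U_\mu(K)e^{-(y-K)/2}\ \text{ for }y>K.
\end{equation}
So $C_K$ preserves $\preceq$, and $C_Kw\preceq w$ for every measure $w$.

For $D\in(0,\infty]$, let $Am\wedge D$ be the exponent with potential $\min(U_{Am}(y),De^{-|y|/2})$. It exists because $e^{y/2}U_{Am}(y)$ increases continuously from $0$ on $[0,\infty)$, by \eqref{eq:min}. If this function reaches $D$ at $y=K$, take $C_KA^+m$ plus its reflection. Otherwise take $Am$.

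We consider three maps on even measures:
\begin{align*}
\Gamma_\beta m&:=e^{-\beta}\exp(Am)=e^{-\beta}\,w*\check w, &&w=\exp(A^+m),\\
\Gc_{\beta,D}m&:=e^{-\beta}\exp(Am\wedge D),\\
\Gt_{\beta,K}m&:=e^{-\beta}\,v*\check v, &&v=C_Kw .
\end{align*}
All three are increasing in $m$ and decreasing in $\beta$, and the last two are dominated by the first. Their \emph{iterates} always start from $m_0=0$, so $m_1=e^{-\beta}\delta_0$ and the iterates increase. If the masses stay bounded, the iterates converge by Proposition~\ref{prop:order}(4). Since $\sA$ contracts $L^1$, the limit is a fixed point, and by monotonicity it is the least one.

\begin{lem}\label{lem:crit}
Let $D\in(0,\infty]$. The set of $\beta$ for which all iterates of $\Gc_{\beta,D}$ have mass at most $1$ is an interval $[\beta_D,\infty)$, with $0\le\beta_D\le\beta_\infty\le1$. The least fixed point $m_D$ of $\Gc_{\beta_D,D}$ is a probability measure.
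\end{lem}
\begin{proof}
By \eqref{eq:pot} and \eqref{eq:adj}, if $m\preceq m'$ then
\begin{equation}\label{eq:contract}
0\le|Am'\wedge D|-|Am\wedge D|\le|m'|-|m|.
\end{equation}
Hence $|m_{n+1}|\le e^{|m_n|-\beta}$, and the set contains $[1,\infty)$. It contains no $\beta<0$. It is closed because each iterate is continuous in $\beta$, and the remaining claims about $\beta_D$ follow from monotonicity.

Suppose that $x:=|m_D|<1$, and put $\eps=x-1-\log x>0$. Iterate $\Gc_{\beta_D-\eps,D}$ starting from $m'_0=m_D$. The sequence increases, and \eqref{eq:contract} gives $|m'_{n+1}|\le xe^{\eps+|m_n'|-x}\le1$ by induction. It dominates the iterates from $0$, which contradicts the definition of $\beta_D$.
\end{proof}

From now on $m_*:=m_\infty$ and $\beta_*:=\beta_\infty$. We check in Section~\ref{sec:fixed} that these are the law and the constant of Proposition~\ref{prop:const}. The following theorem carries most of the work and is proved in Section~\ref{sec:tech}.

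\begin{thm}\label{thm:tech}
There are $c,C>0$ such that the following hold for all large $D$ and $K$.
\begin{enumerate}
\item $\beta_D\le\beta_*-c\log\log D/(\log D)^2$.
\item If $\beta\le\beta_*-C\log K/K^2$, then some iterate $m_n$ of $\Gt_{\beta,K}$ has $U_{m_n}(0)\ge2^K/(50K)$.
\end{enumerate}
\end{thm}

Since $\Gt_{\beta,K}\preceq\Gamma_\beta$, part 2 shows that the iterates of $\Gamma_\beta$ have unbounded mass for every $\beta<\beta_*$. So $\beta_*$ is the critical value of the limiting recursion.

\subsection{A union bound for the tree recursion}

Let $Y=(Y_1,\dots,Y_k)$ be the posterior law of $\sigma_\rho$ given $(T_n,\sigma_{L_n})$, and let $\kappa=1/(k-1)$. In this subsection $\E$ is not conditioned on the root colour. Relative to its unconditional law, the observation has density $kY_a$ given $\sigma_\rho=a$. If $\rho$ is instead a child of a vertex of colour $a$, the density is $\kappa k(1-Y_a)$. The corresponding pair measures for the colours $1$ and $2$ are
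\[
b_n:=k\E[Y_1,Y_2],\qquad \tilde b_n:=\kappa k\E[1-Y_1,1-Y_2].
\]
Both are even. We have $b_0=0$, and by \eqref{eq:bracket}, $b_{n+1}=\E\tilde b_n^{*N}$ with $N\sim\xi$.

The next proposition handles regular trees by coupling with a Poisson number of children, as in \cite{SZ}.

\begin{prop}\label{prop:rec}
Let $k\ge3$, $d'>1$ and $D=\kappa d'$. Suppose that $N\sim\xi$ can be coupled with $N'\sim\pois(d')$ so that $P(N<N')\le\gamma$. If
\begin{equation}\label{eq:reccond}
d'e^{\beta_D+\kappa-D}+ed'\gamma\le1,
\end{equation}
then the model is reconstructible for $\mathcal T_\xi$.
\end{prop}
\begin{proof}
We show by induction that $m:=d'b_n\preceq m_D$. This suffices, because then $|b_n|\le1/d'<1$ for all $n$.

Since $\tilde b_n\preceq\delta_0$, the powers $\tilde b_n^{*j}$ decrease in $j$. Therefore
\[
b_{n+1}\preceq\E\tilde b_n^{*N'}+\gamma\delta_0=e^{-D}\exp(\mu)+\gamma\delta_0,\qquad \mu:=d'\tilde b_n-(d'-D)\delta_0 .
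\]
Let $Z=\sum_{c\ge3}Y_c$, so that $d'-D=Dk\E Z$. For $y\ge0$, \eqref{eq:bracket} gives
\begin{align*}
e^{y/2}U_\mu(y)&=Dk\E\big[\min(Y_2+Z,(Y_1+Z)e^y)-Z\big]\\
&=Dk\E\min\big(Y_2,\;Y_1e^y+Z(e^y-1)\big).
\end{align*}
This is at most $Dk\E Y_2=D$. As $\min(Y_2,\cdot)$ is subadditive, it is also at most
\[
Dk\Big(\E\min(Y_2,Y_1e^y)+(k-2)\E\min(Y_2,Y_3(e^y-1))\Big)=e^{y/2}\big(\kappa U_m+(1-\kappa)U_{Am}\big)(y).
\]
By the induction hypothesis $U_m(0)\le1$ and $Am\preceq Am_D$. So the two bounds and \eqref{eq:V} give $\mu-\kappa\delta_0\preceq Am_D\wedge D$, and hence $\exp(\mu)\preceq e^{\beta_D+\kappa}m_D$. Finally $\delta_0\preceq e^{\beta_D}m_D\preceq e\,m_D$, and \eqref{eq:reccond} yields $d'b_{n+1}\preceq m_D$.
\end{proof}

Taking $d'=d$ and $\gamma=0$, and using $\beta_D\le\beta_*$, gives the bound stated after Theorem~\ref{thm:main}.

\subsection{Revealing all but two colours}

A \emph{channel} is a family of laws $(P_a)_{a\in[k]}$. It is a \emph{degradation} of $(P_a')$ if a sample of $P_a$ can be generated from a sample of $P_a'$ without knowing $a$. Let $P^{(n)}$ be the channel from $\sigma_\rho$ to $(T_n,\sigma_{L_n})$. One obtains $P^{(n+1)}$ by colouring the children of the root and applying $P^{(n)}$ to each of them. This operation preserves degradation.

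In this subsection $k$ is large, the tree is $\mathcal T_d$ or $\mathcal T_{\pois(d)}$, and
\begin{equation}\label{eq:Drange}
0\le D-\log k-\log\log k\le1,\qquad d\le D(k-4)-k^{2/3},\qquad\lambda:=D(k-2).
\end{equation}
Let $m$ be an even measure with $I:=\int e^{x/2}m(dx)\le\kappa\lambda$. The channel $Q_m$ acts as follows. On input $a$, it outputs a triple $(b,c,x)$, with $b<c$ in $[k]$ and $x\in\R$, with probability
\[
\lambda^{-1}\big(e^{x/2}\ind_{a=b}+e^{-x/2}\ind_{a=c}\big)m(dx).
\]
With the remaining probability $1-\tau$, where $\tau=(k-1)I/\lambda$, it outputs $a$ itself. In particular $Q_0=P^{(0)}$.

We use the following criterion. Suppose that a channel has densities $(W_a)$. Suppose also that, for all $b<c$, the integral of $[W_b,W_c]$ over the outputs at which all other $W_a$ vanish is at least $m/\lambda$, as a measure. Then $I\le\kappa\lambda$, and the channel is a degradation of $Q_m$. To see this, set aside for each pair a portion of these outputs that contributes exactly $m/\lambda$. On receiving $(b,c,x)$, sample from that portion conditionally on $\log(W_b/W_c)=x$. On receiving $a$, sample from what is left of $P_a$.

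\begin{lem}\label{lem:reveal}
Let $K=\frac12\log\log k$, $\eta=3/\sqrt{\log k}$ and $e^{-\beta}=(1-\eta)\lambda e^{-D}$. If $P^{(n)}$ is a degradation of $Q_m$, then $P^{(n+1)}$ is a degradation of $Q_{m'}$ with $m'=\Gt_{\beta,K}m$.
\end{lem}
\begin{proof}
We make the observation more informative in two steps.

First, give the root $\pois(D(k-1))$ children and apply $Q_m$ to each. If there are fewer than $d$ children, reveal the root colour as well. In both tree models $P^{(n+1)}$ is a degradation of the result, by discarding children or by simulating from the revealed colour. Given the root colour $a$, the children's outputs form a Poisson process with intensity $D\sum_{b\ne a}Q_m(\cdot\mid b)$. We use the Poisson process with intensity $D\sum_bQ_m(\cdot\mid b)$ as the reference law, and write $\E$ for its expectation. If $Y^i$ is the posterior associated with the $i$th output, the densities are $e^DW_a$, where $W_a=\prod_i(1-Y^i_a)$.

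Second, round each $W_a$ independently. If $W_a<e^{-K}$, let $\widetilde W_a=e^{-K}$ with probability $e^KW_a$ and $\widetilde W_a=0$ otherwise. If $W_a\ge e^{-K}$, let $\widetilde W_a=W_a$. Include the rounding in the output, and use the densities $e^D\widetilde W_a$. Since $\widetilde W_a$ has conditional mean $W_a$, forgetting the rounding recovers the previous channel.

We verify the criterion for the pair $\{1,2\}$; the other pairs are the same. Call an output \emph{remote} if it mentions neither $1$ nor $2$. The outputs that mention a given colour have intensity $D(1+\tau)\le2D$. So the remote ones have intensity at least $D(k-4)$, and there are fewer than $d$ of them with probability at most $1/k$. For $c\ge3$,
\[
\E\prod_{i\text{ remote}}(1-Y^i_c)=\exp\big(-DQ_m(\text{remote}\mid c)\big)\le e^{-D(1-2\kappa)} .
\]
Condition on the non-remote outputs and on $\widetilde W_1,\widetilde W_2$. The probability that $\widetilde W_c\ne0$ for some $c\ge3$ is then at most $ke^Ke^{-D(1-2\kappa)}\le2/\sqrt{\log k}$. Hence the measure in the criterion is at least
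\begin{equation}\label{eq:pairlb}
(1-\eta)\,e^D\E\big([\widetilde W_1,\widetilde W_2];\ \text{no output of the form }(1,2,x)\big).
\end{equation}

The event in \eqref{eq:pairlb} has probability $e^{-2I/(k-2)}$, and given this event $W_1$ and $W_2$ are independent. We have $W_1>0$ only if no output is the single colour $1$, which has probability $e^{-D+(k-1)I/(k-2)}$. In that case $Z_1=-\log W_1$ is the sum of $\log(1+e^x)$ over a Poisson process of intensity $2\cosh(x/2)\,m(dx)$, whose total mass is $2I$. Since $2\cosh(x/2)(1+e^x)^{-1/2}=\sqrt{1+e^{-x}}$, the law of this sum weighted by $e^{-Z_1/2}$ is
\[
e^{-2I}\exp(A^+m+I\delta_0)=e^{-I}w,\qquad w=\exp(A^+m).
\]
Rounding replaces $w$ by $v=C_Kw$. So each of the two colours contributes $e^{-D+I/(k-2)}v$, and \eqref{eq:pairlb} equals $(1-\eta)e^{-D}v*\check v=m'/\lambda$.
\end{proof}

Once the root is misidentified often enough, a second moment argument takes over. Arguments of this kind are standard; see \cite{Sly,GZ}.

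\begin{lem}\label{lem:second}
Assume \eqref{eq:Drange}. Suppose that for some $n$ every estimator of $\sigma_\rho$ from $(T_n,\sigma_{L_n})$ errs with probability at least $(\log k)^{1/3}/(2D)$. Then the model is non-reconstructible.
\end{lem}
\begin{proof}
Let $y_n=k\E\sum_aY_a^2-1$ at depth $n$, and let $\chi=\kappa^2y_n$. The variables $\kappa k(1-Y_a)$ have mean $1$, variance $\chi$ and covariance $-\kappa\chi$. Let $W_a$ be the product of $\kappa k(1-Y^i_a)$ over $N\sim\xi$ independent copies $Y^i$ of $Y$. These are the densities at depth $n+1$. In both tree models $\E W_a^2\le e^{d\chi}$, and $\E W_aW_b\le1$ for $a\ne b$.

Put $\bar W=\frac1k\sum_aW_a$ and $S=\frac1k\sum_aW_a^2-\bar W^2$. Then $y_{n+1}=\E[S/\bar W]$. Also $S\le k\bar W^2$, $\E S\le e^{d\chi}-1$ and $\mathrm{Var}\,\bar W\le(e^{d\chi}-1)/k$. By Chebyshev's inequality,
\begin{equation}\label{eq:yrec}
y_{n+1}\le2\E S+\tfrac k2P(\bar W<\tfrac12)\le4(e^{d\chi}-1)\le4(e^{D\kappa y_n}-1).
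\end{equation}
For the given $n$ we have $\kappa y_n\le\E\max_aY_a\le1-(\log k)^{1/3}/(2D)$. Since $e^D\le ek\log k$, \eqref{eq:yrec} gives $D\kappa y_{n+1}\le1$. From then on $y_{j+1}\le8D\kappa y_j\le y_j/2$. The expected total variation distance is $\frac k2\E|Y_1-Y_2|\le\sqrt{y_j}$, which tends to $0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part 1, let $d'=k(\log k+\log\log k+\beta_*-c\eps_k)-k^{2/3}$ and $D=\kappa d'$. Then
\[
D-\log d'=\beta_*-c\eps_k+O(\log\log k/\log k),\qquad \log\log D/(\log D)^2\sim\eps_k .
\]
If $c$ is small enough, Theorem~\ref{thm:tech}(1) gives $D-\log d'\ge\beta_D+\kappa+1/k$. For $d\ge d'+k^{2/3}$, the coupling in Proposition~\ref{prop:rec} exists with $\gamma=0$ for the Poisson tree. For the regular tree it exists with $\gamma=P(\pois(d')>d)\le e^{-k^{1/4}}$. In both cases \eqref{eq:reccond} holds.

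For part 2, let $d_0=k(\log k+\log\log k+\beta_*-C\eps_k)$ and $D=(d_0+k^{2/3})/(k-4)$. Then \eqref{eq:Drange} holds for all $d\le d_0$. The parameters of Lemma~\ref{lem:reveal} satisfy
\[
\beta=\beta_*-C\eps_k+O(1/\sqrt{\log k}),\qquad \log K/K^2\sim4\eps_k .
\]
If $C$ is large enough, Theorem~\ref{thm:tech}(2) gives an iterate with $U_{m_n}(0)\ge2^K/(50K)\ge(\log k)^{1/3}$. By Lemma~\ref{lem:reveal} and induction, $P^{(n)}$ is a degradation of $Q_{m_n}$. The least error probability for $Q_{m_n}$ is $\frac1k\binom k2\lambda^{-1}U_{m_n}(0)\ge U_{m_n}(0)/(2D)$. Lemma~\ref{lem:second} now applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:tech}

We first describe the critical fixed point $m_*$. We then prove part 1 by Fourier analysis, and part 2 by testing a linearised inequality against two functions.

\subsection{The critical fixed point}\label{sec:fixed}

\begin{proof}[Proof of Proposition~\ref{prop:const}]
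An even probability measure $m$ solves \eqref{eq:rde} exactly when $m=\Gamma_\beta m$ with $\beta=|Am|$. So $m_*$ is a solution. Let $m$ be any solution. It dominates the iterates of $\Gamma_\beta$, so $\beta\ge\beta_*$, and the least fixed point $m'$ of $\Gamma_\beta$ is dominated by both $m$ and $m_*$. By \eqref{eq:contract},
\[
-\log|m'|=|Am|-|Am'|\le1-|m'|,
\]
which forces $|m'|=1$. Proposition~\ref{prop:order}(1) then gives $m=m'=m_*$.

We have $\beta_*=|Am_*|$. The stated formula follows from \eqref{eq:Ahat}, since $(\sqrt p+\sqrt q)^2=1+2\sqrt{pq}=1+\sech(x/2)$. The integrand in that formula is at least $2\sqrt2-2$. The upper bound is Fact~\ref{fact:num}.
\end{proof}

Let $X\sim m_*$, $\phi=\hat m_*$ and $H=H_{m_*}$. The fixed point equation reads $\log\phi=\phi-H-\beta_*$. Thus
\begin{equation}\label{eq:phi}
H(0)=1-\beta_*,\qquad\phi(t)-1-\log\phi(t)=H(t)-H(0).
\end{equation}

\begin{fact}\label{fact:num}
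$\beta_*<0.88$.
\end{fact}

This is proved in Section~\ref{sec:app}. The next lemma uses Pitman's Tauberian theorem \cite{Pit}, \cite[Theorem 8.1.10]{BGT}: if $X$ is symmetric and $1-\E\cos(tX)\sim c_*|t|$ as $t\to0$ with $c_*>0$, then $P(|X|>r)\sim2c_*/(\pi r)$ as $r\to\infty$.

\begin{lem}\label{lem:tail}
We have $P(X>r)\asymp1/r$ for $r\ge1$, and $1-\phi(t)\asymp\min(|t|,1)$ for all $t$.
\end{lem}
\begin{proof}
The function $H_m(t)=(\frac14+t^2)\int\cos(ty)(U_m-U_{Am})\,dy$ is linear in $m$. By \eqref{eq:V} it is smooth in $t$, and it may be differentiated under the integral over $m$. So \eqref{eq:Ahat} gives
\[
c_*^2:=H''(0)=\E\Big[\frac{(\log p)^2}{\sqrt q}+\frac{(\log q)^2}{\sqrt p}-X^2\Big],\qquad p=p(X).
\]
This is positive, because $|X|\le\max(|\log p|,|\log q|)$. Now \eqref{eq:phi} gives $1-\phi(t)\sim c_*|t|$, and Pitman's theorem gives the tail.

It remains to bound $\phi$ away from $1$ away from $t=0$. By \eqref{eq:Ahat}, for $t>0$,
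\[
-\log\phi(t)\ge\E\frac{1-\cos(t\log q)}{\sqrt p}\gtrsim t^2\,\E\big[e^{-3X/2};\,X\ge\max(0,\log t)\big]>0.
\]
For large $t$ this is $\gtrsim t^{0.35}P(\log t\le X\le1.1\log t)$, which tends to infinity by the tail asymptotics. Continuity of $\phi$ finishes the proof.
\end{proof}

\subsection{The capped recursion}

\begin{proof}[Proof of Theorem~\ref{thm:tech}(1)]
Let $\eps=\beta_*-\beta_D\ge0$. Let $\bar m$ be the least fixed point of $\Gc_{\beta_*,D}$, and put $\zeta=1-|\bar m|$. By monotonicity, $\bar m\preceq m_*$ and $\bar m\preceq m_D$.

We first bound $\zeta$ from below. With $r=4\log D$, Lemmas~\ref{lem:A} and~\ref{lem:tail} give
\[
-\log|\bar m|\ge|Am_*|-|Am_*\wedge D|\ge\frac14\int_{|y|>r}\big(\sA U_{m_*}-De^{-|y|/2}\big)dy\ge cP(X>r)-\frac1D .
\]
Hence $\zeta\gtrsim1/\log D$.

Let $u=U_{m_D}-U_{\bar m}$ and $\tilde u=U_{Am_D\wedge D}-U_{A\bar m\wedge D}$, so that $0\le\tilde u\le\sA u$. Let $G$ and $\bar G$ be the Fourier transforms of $m_D$ and $\bar m$; both take values in $(0,1]$. The two fixed point equations give
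\[
\log G-\log\bar G=\eps+G-\bar G-B,\qquad B(t):=\big(\tfrac14+t^2\big)\int\cos(ty)\,(u-\tilde u)\,dy .
\]
Let $\Lambda=\int_0^1G^s\bar G^{1-s}ds$ be the logarithmic mean. It lies between $G$ and $\bar G$, and $\Lambda\le(1+\bar G)/2<1$. Then
\begin{equation}\label{eq:resolvent}
G-\bar G=(\eps-B)\frac{\Lambda}{1-\Lambda},\qquad \eta:=\eps-B(0)=-\log(1-\zeta)-\zeta\ge\frac{\zeta^2}2 .
\end{equation}
By \eqref{eq:adj}, $B(0)\gtrsim\int e^{-|x|}u$. Therefore $0\le B(0)\le\eps$, $\eta\le\eps$ and $\int e^{-|x|}u\lesssim\eps$.

We next bound $B(t)$. For $x\ge0$ we have $|\log p|-x=|\log q|\le e^{-x}$, so
\[
\sA^\dagger(1-\cos t\cdot)(x)-(1-\cos tx)\le2|t|e^{-|x|}.
\]
Split $u-\tilde u$ into $u-\sA u$ and the non-negative function $\sA u-\tilde u$. Applying \eqref{eq:adj} to the first part gives
\begin{equation}\label{eq:B}
B(t)\le(1+4t^2)\big(B(0)+C\eps|t|\big)\le B(0)+C\eps(|t|+|t|^3).
\end{equation}

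By Proposition~\ref{prop:order}(1), both $|\phi-\bar G|$ and $|G-\bar G|$ are at most $(1+4t^2)\zeta$. Also $1-\bar G\ge\zeta$, so $1-\phi\le(2+4t^2)(1-\bar G)$. Lemma~\ref{lem:tail} now yields
\[
1-\Lambda\gtrsim\frac{\min(|t|,1)}{1+t^2}\quad\text{for all }t,\qquad 1-\Lambda\lesssim|t|+\zeta\quad\text{for }|t|\le1 .
\]
Combining these estimates with \eqref{eq:resolvent} and \eqref{eq:B},
\begin{align*}
C\eps\ge\int e^{-y^2/2}u\,dy&=\frac1{\sqrt{2\pi}}\int e^{-t^2/2}\,\frac{G-\bar G}{\frac14+t^2}\,dt\\
&\ge c\eta\int_{-1}^1\frac{\Lambda}{1-\Lambda}dt-C\eps\ \ge\ c\eta\log(1/\zeta)-C\eps,
\end{align*}
where we used $\eta\le\eps$ in the last step. Thus $\eps\gtrsim\eta\log(e/\zeta)\gtrsim\zeta^2\log(e/\zeta)$. The last expression increases on $(0,1]$, and $\zeta\gtrsim1/\log D$.
\end{proof}

\subsection{Linearising the truncated recursion}

Until the final step we assume that $K$ is large and that
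\begin{equation}\label{eq:assume}
\beta=\beta_*-\eps,\quad K^{-2}\le\eps\le\tfrac12,\quad\text{and every iterate of }\Gt_{\beta,K}\text{ has }U_{m_n}(0)\le12 .
\end{equation}
Our aim is to show that $\eps\lesssim\log K/K^2$.

The iterates are supported in $[-K,K]$, so their masses are at most $12e^{K/2}$, and they converge to a fixed point $m^1$. Let $m^0$ be the least fixed point of $\Gt_{\beta_*,K}$. Then $m^0\preceq m^1$ and $m^0\preceq m_*$. For $s\in[0,1]$ put
\[
m^s=(1-s)m^0+sm^1,\qquad w^s=\exp(A^+m^s),\qquad v^s=C_Kw^s,\qquad w_*=\exp(A^+m_*),
\]
and define
\[
u=U_{m^1}-U_{m^0}\ge0,\qquad \cU(r)=\int_0^r\sA u .
\]
The measures $w^s$ and $w_*$ are supported in $[0,\infty)$.

Fix a smooth non-zero function $h_0\ge0$ supported in $[\frac18,\frac14]$. Let $h(x)=h_0(x/K)$ and $f=h*\check h/\int h^2$. Then $0\le f\le1$, and $f$ is supported in $[-K/8,K/8]$. Moreover $f(z)=\int\cos(tz)\,\omega(dt)$ for a probability measure $\omega$ with $\int t^2d\omega=C_1/K^2$, where $C_1$ is a constant. In particular $f(z)\ge1-C_1z^2/K^2$.

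\begin{lem}\label{lem:apriori}
\begin{enumerate}
\item The masses of $m^s$, $w^s$ and $w_*$ are bounded by an absolute constant.
\item There is a constant $r_0$ such that $w^s$ and $w_*$ give mass at least $\frac12$ to $[0,r_0]$.
\item For $r\ge1$, both $w_*([r,\infty))$ and $\int_r^\infty U_{w_*}$ are $O(1/r)$.
\item $w^0\preceq w_*$ and $\int(U_{w_*}-U_{w^0})\lesssim1/K$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Part 1.} Let $m^+$ be the restriction of $m^1$ to $[0,\infty)$. We have $m^+\preceq A^+m^1+12\delta_0$. For $y>0$ this follows from \eqref{eq:V}, and for $y\le0$ from $U_{m^+}(y)=e^{y/2}U_{m^+}(0)$. Hence $w^1\succeq e^{-12}\exp(m^+)\succeq e^{-12}m^+$. As $m^+$ is supported in $[0,K]$, also $v^1\succeq e^{-12}m^+$. Therefore $|m^1|=e^{-\beta}|v^1|^2\gtrsim|m^1|^2$, and $|m^1|$ is bounded. The other masses are bounded because $|A^+m|\le|m|/2$.

\textbf{Part 2.} For $w=\exp(A^+m)$ we have $\int e^{-x/2}dw=\exp(U_{A^+m}(0))=1$. By part 1, the contribution of $x>r_0$ is at most $\frac12$ if $r_0$ is large.

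\textbf{Part 3.} Since $m_*=e^{-\beta_*}w_**\check w_*$, part 2 gives $w_*([r,\infty))\lesssim P(X\ge r-r_0)$. Lemma~\ref{lem:tail} gives the first bound, and the second follows from it.

\textbf{Part 4.} The measures $w^0$ and $v^0$ agree on $[0,K)$. If $f(x-x')\ne0$ and $\max(x,x')\ge K$, then both $x$ and $x'$ are at least $7K/8$. Hence
\[
(\Gamma_{\beta_*}m^0)(f)-m^0(f)\le w^0([7K/8,\infty))^2\le\Big(\int_{7K/8}^\infty U_{w_*}\Big)^2\lesssim K^{-2}.
\]
By \eqref{eq:H} and $H_{m^0}(0)\le1-\beta_*$, the Fourier transform of $\Gamma_{\beta_*}m^0$ is at least $\exp(\hat m^0(t)-1-4t^2)$. Put $x=m^0(f)=\int\hat m^0d\omega\in[0,1]$. Jensen's inequality gives
\[
\exp(x-1-4C_1/K^2)\le x+C/K^2 .
\]
Since $e^{x-1}-x\ge(1-x)^2/(2e)$, we get $1-|m^0|\le1-x\lesssim1/K$. By \eqref{eq:contract},
\[
|w_*|-|w^0|=e^{|Am_*|/2}-e^{|Am^0|/2}\lesssim1/K,
\]
and \eqref{eq:pot} gives the claim.
\end{proof}

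By Proposition~\ref{prop:order}(2) and Lemma~\ref{lem:A},
\begin{equation}\label{eq:ds}
\partial_sU_{w^s}=w^s*(\ind_{y>0}\,\sA u).
\end{equation}
So $\Delta_s:=U_{w^s}-U_{w^0}$ is non-negative and supported in $[0,\infty)$. Parts 1 and 2 of Lemma~\ref{lem:apriori} give
\begin{equation}\label{eq:Delta}
\int\Delta_s\lesssim1,\qquad\int_0^r\Delta_s\lesssim\cU(r),\qquad\int_0^{r+r_0}\Delta_s\ge\frac s2\,\cU(r).
\end{equation}
Let $\bar w^s$ be the restriction of $w^s$ to $[0,K/2]$, and define the even measure
\[
M:=e^{-\beta_*}\int_0^1\bar w^s*(\bar w^s)^\vee\,ds .
\]

\begin{lem}\label{lem:linear}
We have $u\ge M*(\ind_{[-K/2,K/2]}\,\sA u)+c\eps e^{-|y|/2}$ everywhere.
\end{lem}
\begin{proof}
The fixed point equations give
\[
m^1-m^0=(1-e^{-\eps})m^1+e^{-\beta_*}(v^1*\check v^1-v^0*\check v^0).
\]
Since $m^1\succeq e^{-\beta}\delta_0$, the first term has potential at least $c\eps e^{-|y|/2}$. By \eqref{eq:CK} and \eqref{eq:ds}, $\partial_sU_{v^s}$ is non-negative and agrees with $\partial_sU_{w^s}$ on $(-\infty,K]$. It is therefore at least $\bar w^s*(\ind_{(0,K/2]}\,\sA u)$. The derivative in $s$ of the potential of $v^s*\check v^s$ is $\check v^s*\partial_sU_{v^s}$ plus its reflection. Now use $v^s\ge\bar w^s$ and integrate over $s$.
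\end{proof}

\subsection{The size of the perturbation}

Lemma~\ref{lem:linear} says that $u$ is a positive supersolution for convolution with $M$. This is impossible if $M$ has mass much larger than $1+1/K$ near the origin, so $u$ must be small. To make this precise, let
\[
\theta_r(x)=(1-x^2/r^2)_+^3,\qquad \ell=\tfrac12\min\big(\tfrac12,C_1^{-1/2}\big)K .
\]

\begin{lem}\label{lem:small}
We have $\cU(\ell)\lesssim1/K$ and $\int_{-\ell/2}^{\ell/2}u\lesssim1/K$.
\end{lem}
\begin{proof}
Let $J=[K/8,K/4]$. The function $u$ is bounded and Lipschitz, with absolute constants, so $|\sA u-u|\lesssim e^{-y}$ on $J$. Also $u\gtrsim K^{-2}e^{-y/2}$ there. Hence $\sA u\ge(1-1/K)u$ on $J$, and Lemma~\ref{lem:linear} gives $u\ge(1-1/K)M*(\ind_Ju)$.

As $h$ is supported in $J$, we have the Picone-type inequality
\[
2h(x)h(x')\le h(x)^2\frac{(\ind_Ju)(x')}{u(x)}+h(x')^2\frac{(\ind_Ju)(x)}{u(x')}.
\]
Put $x'=x+z$ and integrate against $dx\,M(dz)$. Since $M$ is even, we obtain
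\begin{equation}\label{eq:picone}
M(f)\le(1-1/K)^{-1}.
\end{equation}

We now bound $M(f)$ from below. Write $\theta=\theta_{2\ell}$. For $x,x'\ge0$, the choice of $\ell$ gives $f(x-x')\ge\theta(\max(x,x'))\ge\theta(x)\theta(x')$. Therefore
\[
M(f)\ge e^{-\beta_*}\int_0^1w^s(\theta)^2\,ds .
\]
By Lemma~\ref{lem:apriori}(3), $w_*(\theta)\ge|w_*|-C/K$. By \eqref{eq:pot}, \eqref{eq:Delta}, Lemma~\ref{lem:apriori}(4) and $|\theta''|\lesssim K^{-2}$,
\[
w^s(\theta)-w_*(\theta)=\int\big(\tfrac14\theta-\theta''\big)\big(\Delta_s-(U_{w_*}-U_{w^0})\big)\ge cs\,\cU(\ell)-C/K .
\]
Since $e^{-\beta_*}|w_*|^2=1$, it follows that $M(f)\ge1-C/K+c\,\cU(\ell)$. Comparing with \eqref{eq:picone} proves the first bound. The second follows from
\[
\cU(\ell)=\int_{-\infty}^{\log(e^\ell-1)}q^{3/2}u\ge2^{-3/2}\int_0^{\ell/2}u .\qedhere
\]
\end{proof}

\subsection{Final step}

The second test function is almost subharmonic for the random walk with step law $m_*$, perturbed near the origin by $\sA^\dagger$. It grows like $\log|y|$ until $|y|$ is of order $K$. Its construction is in Section~\ref{sec:app}.

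\begin{fact}\label{fact:test}
For large $K$ there is an even $C^2$ function $F\ge0$, supported in $[-\ell/2,\ell/2]$, such that
\[
F,|F'|,|F''|\lesssim\log K,\qquad\int Fe^{-|y|/2}dy\gtrsim1,\qquad\sA^\dagger(m_**F)\ge F-C\frac{\log K}K .
\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:tech}(2)]
Assume \eqref{eq:assume}. Let $\psi$ be a $C^2$ function with $\psi,\psi',\psi''=O(\log K)$. By \eqref{eq:pot}, \eqref{eq:Delta} and Lemmas~\ref{lem:apriori} and~\ref{lem:small},
\begin{align*}
|w^s(\theta_\ell\psi)-w_*(\psi)|&\lesssim\log K\Big(\int_{-\ell}^\ell|U_{w^s}-U_{w_*}|+w_*(1-\theta_\ell)\Big)\\
&\lesssim\log K\big(\cU(\ell)+1/K\big)\lesssim\frac{\log K}K .
\end{align*}
We have $\bar w^s\ge\theta_\ell w^s$ as measures. Applying the last estimate to each of the two factors in $M$ gives
\[
M*F\ge m_**F-C\log K/K
\]
everywhere. Multiply the inequality of Lemma~\ref{lem:linear} by $F$ and integrate. Using Lemma~\ref{lem:small},
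\[
\int Fu\ \ge\ c\eps+\int_{-\ell}^\ell(M*F)\,\sA u\ \ge\ c\eps+\int_{-\ell}^{\ell}(m_**F)\,\sA u-C\frac{\log K}{K^2}.
\]
For $|x|\le\ell/2$, both $\log p$ and $\log q$ lie in $[-\ell,\ell]$. So \eqref{eq:adj}, Fact~\ref{fact:test} and Lemma~\ref{lem:small} give
\[
\int_{-\ell}^{\ell}(m_**F)\,\sA u\ \ge\int_{-\ell/2}^{\ell/2}\sA^\dagger(m_**F)\,u\ \ge\int Fu-C\frac{\log K}{K^2}.
\]
Together these show that $\eps\lesssim\log K/K^2$. Thus \eqref{eq:assume} fails for $\eps=C\log K/K^2$ when the constant $C$ is large enough. By monotonicity, for every $\beta\le\beta_*-C\log K/K^2$ some iterate has $U_{m_n}(0)>12$.

It remains to pass from $12$ to $2^K/(50K)$. Suppose that $U_{m_n}(0)\ge j$ for an integer $12\le j\le K$. Since $m_n$ is even, $U_{m_n}(y)\ge U_{m_n}(0)e^{-|y|/2}$, so $m_n\succeq j\delta_0$. Now $A^+(j\delta_0)=j(\sqrt2\,\delta_{\log2}-\delta_0)$. Its exponential has an atom at $j\log2<K$ of mass
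\[
e^{-j}(\sqrt2j)^j/j!\ge2^{j/2}/(e\sqrt j).
\]
As $\beta\le1$, it follows that $U_{m_{n+1}}(0)\ge2^j/(e^3j)\ge j+1$. By induction we reach $j=\lfloor K\rfloor$, and one more step proves the claim.
\end{proof}

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Fact~\ref{fact:num}]
If $1-\beta_*>\frac18$ there is nothing to prove. Otherwise \eqref{eq:H} and \eqref{eq:phi} give $2(\phi-1-\log\phi)\le t^2$. For $s\in(0,1]$ we have
\[
9(1-s)^2\le2(s^3-1-3\log s),
\]
because the right side minus the left vanishes at $s=1$ and has derivative $6(s-1)^3/s\le0$. Taking $s=\phi^{1/3}$ gives $\phi(t)\ge(1-|t|/3)^3$ for all $t$.

We use $\sech(x/2)=\int\sech(\pi t)e^{itx}dt$. The moments $\int|t|^j\sech(\pi t)\,dt$ equal
\[
\frac{4\,j!}{\pi^{j+1}}\sum_{n\ge0}\frac{(-1)^n}{(2n+1)^{j+1}}.
\]
For $j=0$ and $j=2$ they are $1$ and $\frac14$. For $j=1$ the series is Catalan's constant $0.9159\ldots$, so the moment is less than $0.372$. For $j=3$ it is less than $24/\pi^4<\frac14$. Hence
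\[
\E\sech(X/2)\ge\int(1-|t|/3)^3\sech(\pi t)\,dt\ge1-0.372+\tfrac1{12}-\tfrac1{108}>0.7 .
\]
The function $S\mapsto2/(1+\sqrt{1+S})$ is convex, so on $[0,1]$ it is at most $1-(3-2\sqrt2)S$. Therefore $1-\beta_*\ge0.7(3-2\sqrt2)>0.12$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:test}]
Write $\cL\psi=\sA^\dagger(m_**\psi)$. This operator preserves positivity, and $\cL1\le1$. Let $g(y)=\sech(y/2)$ and
\[
R(y):=\sum_{j\ge0}(1-1/K)^j\,(m_*^{*j}*g)(y)=\int\frac{\sech(\pi t)\cos(ty)}{1-(1-1/K)\phi(t)}\,dt .
\]
By Lemma~\ref{lem:tail}, the denominator is $\asymp1/K+\min(|t|,1)$. Hence $0\le R\le R(0)\lesssim\log K$, and $R'$ and $R''$ are bounded by an absolute constant. The function $a:=R(0)-R$ satisfies $0\le a(y)\lesssim|y|$. For $1\le|y|\le K$,
\begin{equation}\label{eq:alower}
a(y)\ge c\int_{1/K}^1\frac{1-\cos ty}t\,dt\ge c\log|y|-C .
\end{equation}
The series gives $m_**a-a=g-\frac1Km_**R$. In particular $m_**a$ is a non-negative Lipschitz function bounded by $C(1+|y|)$.

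For $x\ge0$ we have $1-q^{3/2}\lesssim e^{-x}$ and $0\le|\log p|-x\le e^{-x}$. Therefore
\[
\cL a(x)\ge(m_**a)(x)-C(1+x)e^{-x}\ge a(x)+g(x)-R(0)/K-C(1+x)e^{-x}.
\]
So there is a constant $x_0$ such that $\cL a\ge a-R(0)/K$ for $|x|\ge x_0$. Choose a constant $C_2$ with $a\le C_2$ on $[-x_0,x_0]$.

Let $z=1-\theta_{\ell/2}$. By Taylor's formula, the symmetry of $X$ and Lemma~\ref{lem:tail},
\[
m_**z-z\lesssim\E\min(1,X^2/K^2)\lesssim1/K .
\]
Since $z(0)=0$ and $|z'|\lesssim1/K$, it follows that $\cL z\le z+C/K$. Now put
\[
b=a-C_2-R(0)z .
\]
Then $b\le0$ for $|y|\le x_0$ and for $|y|\ge\ell/2$. Wherever $b>0$, the bounds above give $\cL b\ge b-C\log K/K$.

Fix a convex $C^2$ function $\Psi$ that vanishes exactly on $(-\infty,0]$, with $0\le\Psi'\le1$ and $\Psi''$ bounded. Let $F=\Psi(b)$. It has the required support and the required bounds on $F,F',F''$. By \eqref{eq:alower}, $b\ge1$ on a fixed unit interval for all large $K$, so $\int Fe^{-|y|/2}dy\gtrsim1$. Finally, since $\Psi(0)=0$ and $\cL1\le1$, Jensen's inequality gives $\cL F\ge\Psi(\cL b)$. Where $b>0$, this is at least $F-C\log K/K$. Elsewhere $\cL F\ge0=F$.
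\end{proof}

\end{document}
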